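\documentclass[11pt]{article}
\usepackage{mathpazo,fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OK}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rms}{\operatorname{rms}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\bor}{\mathsf{b}}

\begin{document}

\title{\textbf{An Exponential Lower Bound for Borsuk's Problem\\ via Weak Polar-Pairs of Point-Sets}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
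The \emph{Borsuk number} $\bor(d)$ is the least $k$ such that every set of diameter one in $\R^d$ splits into $k$ parts of smaller diameter. Kahn and Kalai disproved Borsuk's conjecture by showing that $\bor(d)\ge 2^{\Omega(\sqrt d)}$, while the known upper bounds are exponential in $d$. In this paper we prove that $\bor(d)\ge c^{\,d}$ for an absolute constant $c>1$ and all large $d$. Consequently $\bor(d)=2^{\Theta(d)}$, which answers a question of Kalai. The proof combines weak polar-pairs of point-sets, which resemble a gadget from the study of the closest pair problem, with a tower of number fields whose Galois groups are expanders.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper determines how fast the number of parts in Borsuk's partition problem grows with the dimension. The \emph{diameter graph} of a finite point-set $P\subseteq\R^d$ has vertex set $P$ and edge set
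\[
\{uv:\ u,v\in P,\ \|u-v\|_2=\operatorname{diam}(P)\}.
\]
A partition of $P$ into parts of smaller diameter is exactly a proper coloring of this graph. The \emph{Borsuk number} $\bor(d)$ is the least $k$ such that every set of diameter one in $\R^d$, finite or not, splits into $k$ parts of smaller diameter.

Borsuk \cite{Bor33} asked in 1933 whether $\bor(d)\le d+1$. Kahn and Kalai \cite{KK93} showed that $\bor(d)\ge(1.203\ldots+o(1))^{\sqrt d}$, and Raigorodskii \cite{Rai99} raised the base to $1.225\ldots$. In the other direction, Schramm \cite{Sch88} and Bourgain and Lindenstrauss \cite{BL91} proved that $\bor(d)\le(\sqrt{3/2}+o(1))^d$. To our knowledge, no published lower bound goes beyond the form $c^{\sqrt d}$. Whether $\bor(d)$ is exponential in $d$ is the first problem in Kalai's survey \cite{Kal15}.

One ingredient of our proof resembles a notion of David, Karthik and Laekhanukit \cite{DKL19}. They call two point-sets $A,B$ a \emph{polar-pair} if all crossing pairs in $A\times B$ are at one common distance and all inner pairs are farther apart. Appending a polar-pair to an instance of the bichromatic closest pair problem shifts all crossing distances alike, so the appended coordinates can do useful work without disturbing the crossing pairs. We need only the condition on crossing pairs, stated for inner products, and we call $(A,B)$ a \emph{weak polar-pair} if $\langle x,x'\rangle$ is the same for all $x\in A$ and $x'\in B$.

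\subsection{Our Results and Contributions}

The main result is an exponential lower bound on $\bor(d)$, stated in Section~\ref{sec:bounds}. The main conceptual step is a way to make two points carry a certificate about their own inner product. It is outlined in Section~\ref{sec:overview}.

\subsubsection{Bounds on the Borsuk Number}\label{sec:bounds}

\begin{theorem}\label{thm:main}
There is a constant $c>1$ such that, for every sufficiently large $d$, there is a nonempty finite set $P\subseteq\R^d$ of unit vectors with the following properties.
\begin{enumerate}
\item For all $u,v\in P$, $\langle u,v\rangle\ge0$.
\item Every subset of $P$ that contains no two orthogonal vectors has size at most $c^{-d}|P|$.
\end{enumerate}
\end{theorem}

Such a set has diameter $\sqrt2$, attained precisely by its orthogonal pairs. Thus every subset of smaller diameter has at most $c^{-d}|P|$ points. Together with the known upper bound, this gives the following.

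\begin{corollary}\label{cor:main}
$\bor(d)=2^{\Theta(d)}$. The lower bound holds already for finite sets.
\end{corollary}

Our constant $c$ is extremely close to $1$, and we have not tried to optimize it. Table~\ref{tab} compares the bounds.

\begin{table}[ht]
\centering
\begin{tabular}{|l||l|l|}
\hline
\textbf{Type} & \textbf{Bound on $\bor(d)$} & \textbf{From}\\
\hline
Lower & $(1.203\ldots+o(1))^{\sqrt d}$ & \cite{KK93}\\
Lower & $(1.225\ldots+o(1))^{\sqrt d}$ & \cite{Rai99}\\
Lower & $c^{\,d}$ for some $c>1$ & This paper\\
Upper & $(\sqrt{3/2}+o(1))^{d}$ & \cite{Sch88,BL91}\\
\hline
\end{tabular}
\caption{Asymptotic Bounds on the Borsuk Number}\label{tab}
\end{table}

\subsubsection{Connection between Polar-Pairs and Diameter Graphs}\label{sec:overview}

Kahn and Kalai make inner products nonnegative by squaring them, which squares the dimension. We keep the dimension linear by penalizing every pair of points that fails to \emph{certify} that its inner product is zero.

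Our points $x$ are vectors of constant length over the integers of a totally real number field of degree $n$. Their inner product is
\[
\Psi(x,x')=\Tr\Bigl(s(x,x')+\tau\sum_E E(x,x')^2\Bigr).
\]
The leading term of the polynomial $s$ is $t^{18}$, where $t$ is essentially the dot product of $x$ and $x'$. This term makes $\Psi$ positive semidefinite, and the rank of $\Psi$ is $O(n)$. The polynomials $E$ are tests, which check a certificate that $\Tr s=0$. A nonzero algebraic integer $E$ has $\Tr E^2\ge n$, so one failed test forces $\Psi\ge0$. If all tests pass, then $\Psi=0$, except for some degenerate pairs that are rare enough to be removed by sampling.

It remains to show that every subset of density $e^{-\Omega(n)}$ contains many pairs that pass the tests. The certificate is encoded in the \emph{direction} of the difference of two points, and the pigeonhole principle finds any given direction in a dense set. However, there is a circularity. The certificate is a statement about $t$, and moving the points in order to write the certificate changes $t$.

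Weak polar-pairs remove the circularity. We append auxiliary coordinates and show that every dense set contains many large weak polar-pairs. Inside one of them, $t$ is the same for all crossing pairs. We may therefore fix $t$ first and choose the pair that carries the certificate afterwards.

\subsection{Related Works}

Much of the work on Borsuk's problem concerns the first dimension in which the conjecture fails. Bondarenko \cite{Bon14} gave a counterexample in dimension $65$, Jenrich and Brouwer \cite{JB14} gave one in dimension $64$, and a recent preprint \cite{OAI26b} gives one in dimension $9$. For the asymptotic question, see the surveys \cite{Kal15,Ell21}.

Kalai \cite{Kal15} proposed algebraic-geometry codes as a route to an exponential bound. Rings of integers with bounded root discriminant are an arithmetic counterpart of these codes \cite{Gur03}. They were recently used to disprove the Erd\H{o}s unit distance conjecture \cite{OAI26a}. We rely on a feature that codes over finite fields lack: in a totally real field, a sum of squares vanishes only if every term does.

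Several steps of the proof adapt known ideas. Realizing a polynomial kernel by tensor powers is the idea of \cite{KK93}. Our fields are obtained by adding relations to a Galois group, as in Hajir, Maire and Ramakrishna \cite{HMR21}. The relations are those of the Golod--Shafarevich groups with property (T) found by Ershov \cite{Ers08} and by Ershov and Jaikin-Zapirain \cite{EJ10}. Section~\ref{sec:tuning} applies the Frankl--Wilson method \cite{FW81} to a lattice. It then follows Keevash and Long \cite{KL17}, who combined that method with dependent random choice and sums of primes. The final sampling step is the argument of Kleitman and Winston \cite{KW82}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Number Fields.}
Let $K$ be a totally real number field of degree $n$, with ring of integers $\OK$, different $\fd$, and set of real embeddings $\Sigma$. We identify $x\in K$ with $(\sigma x)_{\sigma\in\Sigma}\in\R^n$. The Euclidean inner product is then $\Tr(xy)$. The lattice dual to $\OK$ is $\fd^{-1}$, and $\covol(\OK)^2$ is the norm of $\fd$. We write
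\[
\rms(x)=\|x\|_2/\sqrt n,\qquad B(R)=\{x\in\OK:\ |\sigma x|\le R\text{ for all }\sigma\in\Sigma\}.
\]
For vectors $x,y$ over $K$, the symbol $\langle x,y\rangle$ denotes $\sum_i x_iy_i\in K$.

Every nonzero $x\in\OK$ has $\prod_\sigma|\sigma x|\ge1$. By the AM--GM inequality,
\begin{equation}\label{eq:amgm}
\Tr(x^2)\ge n\qquad\text{for all }x\in\OK\setminus\{0\}.
\end{equation}
For the same reason, a half-open unit cube contains at most one point of $\OK$. Hence $|B(R)|\le(2R+1)^n$ for every positive integer $R$.

\paragraph{Groups.}
Throughout, $p=227$ and
\[
\Gamma=\langle x_1,\dots,x_{16}\mid x_i^p,\ [[x_i,x_j],x_j]\ \ (i\ne j)\rangle .
\]
This presentation has $256$ relators.

\begin{fact}[{\cite[Section 7]{EJ10}}]\label{fact:T}
The group $\Gamma$ has property (T), because $p>(16-1)^2$.
\end{fact}

We use two standard consequences \cite{BHV08}. There is a constant $\delta>0$ such that, in every orthogonal representation of $\Gamma$,
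\begin{itemize}
\item $\sum_j\|x_j\theta-\theta\|_2^2\ge\delta\|\theta\|_2^2$ whenever $\theta$ is orthogonal to the invariant vectors;
\item every $1$-cocycle is a coboundary.
\end{itemize}

\begin{fact}[{Shafarevich; see \cite[Chapter 11]{Koc02}}]\label{fact:shaf}
Let $S$ be a set of $g$ primes congruent to $1$ modulo the odd prime $p$. The Galois group of the maximal pro-$p$ extension of $\Q$ unramified outside $S$ has a minimal pro-$p$ presentation with $g$ generators and at most $g$ relators.
\end{fact}

\begin{fact}[{Golod--Shafarevich, Vinberg; see \cite[Chapter 7]{Koc02} and \cite{HMR21}}]\label{fact:GS}
Suppose that a pro-$p$ group has a presentation with $g$ generators, at most $r_2$ relators of Zassenhaus depth at least $2$, and at most $r_3$ further relators of depth at least $3$. If $1-gu+r_2u^2+r_3u^3<0$ for some $u\in(0,1)$, then the group is infinite.
\end{fact}

The relators of a minimal presentation have depth at least $2$. Double commutators and $p$-th powers have depth at least $3$.

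\paragraph{Lattices, Cubes and Primes.}
The \emph{density} of a subset of a finite set is its relative size. We need three more classical results.

\begin{fact}[\cite{Ban93}]\label{fact:ban}
The Euclidean covering radius of a lattice of rank $k$ is at most $k$ divided by the length of a shortest nonzero vector of the dual lattice.
\end{fact}

\begin{fact}[\cite{Kle66}]\label{fact:kle}
A subset of $\{\pm1\}^n$ of Hamming diameter at most $2j<n$ has at most $\sum_{i\le j}\binom ni$ elements. Consequently, for fixed $\varepsilon\in(0,1)$ and large $n$, every subset of density greater than $e^{-\varepsilon^2n/3}$ contains two points that agree in at most $\varepsilon n$ coordinates.
\end{fact}

\begin{fact}[\cite{Has51}]\label{fact:primes}
For every $\eta>0$, every sufficiently large odd integer $T$ is a sum of three primes, each within $\eta T$ of $T/3$.
\end{fact}

\section{A Tower of Number Fields with Expanding Galois Groups}\label{sec:fields}

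In this section we construct the fields and prove the two properties that we need. Their integers approximate every point of $\R^n$ within a constant. Moreover, every integer of trace zero has a small certificate of this fact.

Fix $16$ distinct primes congruent to $1$ modulo $p$, let $\rho$ be their product, and put $r=10\rho$. These are absolute constants.

\begin{lemma}[The Fields]\label{lem:fields}
For every $n=p^i$ there is a totally real Galois extension $K/\Q$ of degree $n$ such that the following hold.
\begin{enumerate}
\item The group $G=\operatorname{Gal}(K/\Q)$ is a quotient of $\Gamma$.
\item $\rho\,\fd^{-1}\subseteq\OK$, and some element of $\OK$ has trace $1$.
\item There is a fractional ideal $\fa$ with $\OK\subseteq\fa\subseteq\rho^{-1}\OK$ that is an integral lattice of covolume $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the presentation in Fact~\ref{fact:shaf} for our $16$ primes, and add the $256$ relators of $\Gamma$ in its generators. At $u=1/8$ we have $1-16u+16u^2+256u^3=-1/4$. By Fact~\ref{fact:GS}, the resulting pro-$p$ group is infinite. Hence it has a quotient $G$ of order $p^i$ for every $i$. This $G$ is a quotient of $\Gamma$, and it is the Galois group of a field $K$ that is unramified outside the $16$ primes. Since $n$ is odd, $K$ is totally real.

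The ramification indices $e_{\mathfrak p}$ are powers of $p$, and $p\nmid\rho$. So the ramification is tame. Therefore the trace maps $\OK$ onto $\Z$, and $\fd=\prod\mathfrak p^{e_{\mathfrak p}-1}$ divides $\rho\OK$. All exponents $e_{\mathfrak p}-1$ are even, so $\fd^{-1}=\fa^2$ for some $\fa$ between $\OK$ and $\fd^{-1}$. The dual lattice of $\fa$ is $\fd^{-1}\fa^{-1}=\fa$. Thus $\fa$ is integral and has covolume $1$.
\end{proof}

From now on, $K$ is one of these fields. Note that $\covol(\OK)\le\rho^{n/2}$. We write $\gamma_j\in G$ for the image of $x_j^{-1}$.

\subsection{Rounding to Integers}

\begin{lemma}[Rounding]\label{lem:round}
For every $y\in\R^n$ there is $x\in\OK$ with $\|x-y\|_\infty\le r$.
\end{lemma}

\begin{proof}
Let $\varphi$ be the fourfold convolution of the indicator function of $[-\frac12,\frac12]$. It is supported on $[-2,2]$, with $\hat\varphi(0)=1$ and $|\hat\varphi(u)|\le\min(1,|u|^{-4})$. By Poisson summation,
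\[
\sum_{x\in\OK}\prod_\sigma\varphi\Bigl(\frac{\sigma x-y_\sigma}{5\rho}\Bigr)\ \ge\ \frac{(5\rho)^n}{\covol(\OK)}\Bigl(1-\sum_{0\ne\xi\in\fd^{-1}}\prod_\sigma|\hat\varphi(5\rho\,\sigma\xi)|\Bigr).
\]
Put $\eta=\rho\xi\in\OK$. We have $|\hat\varphi(5u)|\le|5u|^{-1}\min(1,|u|^{-3})$ and $\prod_\sigma|\sigma\eta|\ge1$. So the term of $\xi$ is at most $5^{-n}\prod_\sigma\min(1,|\sigma\eta|^{-3})$. Each half-open unit cube contains at most one $\eta$. Hence the sum over $\xi$ is at most $5^{-n}(2+2\zeta(3))^n<1$. The left side is therefore positive, and any $x$ that contributes to it is within $10\rho$ of $y$.
\end{proof}

It follows that every lattice $\Lambda\supseteq\OK$ has a fundamental domain inside $[-r,r]^n$. Thus, for $R\ge r$,
\begin{equation}\label{eq:count}
\frac{(2R-2r)^n}{\covol(\Lambda)}\ \le\ \bigl|\Lambda\cap[-R,R]^n\bigr|\ \le\ \frac{(2R+2r)^n}{\covol(\Lambda)} .
\end{equation}
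In particular, $|B(2r)|\ge2^n$.

\begin{corollary}[Digits]\label{cor:digits}
Let $M\ge2$ and $h\ge1$ be integers. Every $x\in\OK$ equals $\sum_{i=0}^hx_iM^i$, where $x_i\in B(rM)$ for $i<h$, and $x_h\in\OK$ satisfies $|\sigma x_h|\le|\sigma x|/M^h+2r$ for all $\sigma$.
\end{corollary}

\begin{proof}
Round $x/M$ to $x'\in\OK$ and put $x_0=x-Mx'$. Then $x_0\in B(rM)$ and $|\sigma x'|\le|\sigma x|/M+r$. Repeat with $x'$.
\end{proof}

\subsection{Certifying That a Trace Is Zero}

\begin{lemma}[Bounded Flows]\label{lem:flow}
There is an absolute constant $C$ such that every $s\in\OK$ with $\Tr s=0$ can be written as
\[
s=\sum_{j=1}^{16}(\gamma_j-1)y_j,\qquad y_j\in\OK,\quad\rms(y_j)\le C(\rms(s)+1).
\]
\end{lemma}

\begin{proof}
The group $G$ acts on $\R^n$ by permuting the coordinates transitively, and $\Gamma$ acts through $G$. Define $\partial:(\R^n)^{16}\to\R^n$ by $\partial y=\sum_j(\gamma_j-1)y_j$. Its adjoint is $\partial^*\theta=((x_j-1)\theta)_j$. Let $V=\ker\partial$, so that $V^\perp$ is the image of $\partial^*$. We find a short real solution and some integral solution, and then show that they can be brought close together.

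\emph{A real solution.} The vector $s$ is orthogonal to the constants, and $\partial\partial^*\succeq\delta I$ on that subspace by Fact~\ref{fact:T}. Hence $y^{\R}=\partial^*(\partial\partial^*)^{-1}s$ satisfies $\partial y^{\R}=s$ and $\|y^{\R}\|_2\le\delta^{-1/2}\|s\|_2$.

\emph{An integral solution.} Take $\alpha\in\OK$ with $\Tr\alpha=1$. Then
\[
\sum_{g\in G}(1-g^{-1})(s\cdot g\alpha)=s\Tr\alpha-\alpha\Tr s=s .
\]
The $\gamma_j$ generate the finite group $G$, and $gg'-1=(g-1)g'+(g'-1)$. So $(g-1)\OK\subseteq\partial(\OK^{16})$ for every $g\in G$. Thus $s=\partial y^{\Z}$ for some $y^{\Z}\in\OK^{16}$.

\emph{The lattice of circulations.} The lattice $L=V\cap\OK^{16}$ spans $V$, because $\partial$ maps $\OK^{16}$ into $\OK$. Its dual is the orthogonal projection of $(\fd^{-1})^{16}$ onto $V$. Let $\xi\in(\fd^{-1})^{16}$ have projection $\xi_V\ne0$.

For any $\xi'\in(\R^n)^{16}$, the assignment $x_j\mapsto\xi'_j$ extends to a $1$-cocycle of the free group on $x_1,\dots,x_{16}$. Let $\mathcal R\xi'$ be the list of its values on the $256$ relators of $\Gamma$. Each value is a signed sum of at most $p$ vectors of the form $g\xi'_j$ with $g\in G$. Hence the linear map $\mathcal R$ has norm $O(1)$, and the entries of $\mathcal R\xi$ lie in $\fd^{-1}$. The kernel of $\mathcal R$ consists of the cocycles of $\Gamma$. By Fact~\ref{fact:T}, these are exactly the coboundaries, so $\ker\mathcal R=V^\perp$. Therefore $\mathcal R\xi_V=\mathcal R\xi\ne0$. By \eqref{eq:amgm}, $\|\mathcal R\xi\|_2\ge\sqrt n/\rho$, and so $\|\xi_V\|_2=\Omega(\sqrt n)$.

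By Fact~\ref{fact:ban}, $L$ has covering radius $O(\sqrt n)$ in $V$. Choose $\ell\in L$ within this distance of $y^{\Z}-y^{\R}\in V$, and take $y=y^{\Z}-\ell$.
\end{proof}

\section{Prescribed Distances in Dense Sets}\label{sec:tuning}

In this section we show that dense sets of lattice points realize prescribed distances exactly. This will let us adjust a trace to be exactly zero. For a positive integer $m$, put
\[
D=mn,\qquad\cA_m=\fa^m\cap[-200r,200r]^D\subseteq\R^D .
\]
By \eqref{eq:count}, $(398r)^D\le|\cA_m|\le(402r)^D$. Call a prime $q$ \emph{admissible} if $0.49D\le q\le0.51D$.

\begin{lemma}[One Distance]\label{lem:FW}
Let $D$ be sufficiently large and let $q$ be admissible. Every $S\subseteq\cA_m$ of density at least $e^{-D/20}$ contains $a,a'$ with $\|a-a'\|_2^2=2q$.
\end{lemma}

\begin{proof}
Suppose that $S$ contains no such pair. Let $T$ be the set of points of $S$ that lie in a given open ball of radius $\sqrt q$ and whose squared norm has a given parity. For distinct $a,a'\in T$, the integer $\|a-a'\|_2^2$ is even, lies in $(0,4q)$, and differs from $2q$. So it is not divisible by $q$.

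Hence the matrix $\bigl(1-\|a-a'\|_2^{2(q-1)}\bigr)_{a,a'\in T}$ is the identity modulo $q$. As a function of $a$, each column is an integer polynomial of degree at most $q-1$ in $D+1$ quantities: the coordinates of $a$ in a lattice basis, and $\|a\|_2^2$. Therefore $|T|\le\binom{D+q}{q-1}$. Each open ball of radius $\sqrt q$ thus contains at most $2\binom{D+q}{q-1}\le e^{0.97D}$ points of $S$.

Such a ball has volume $(2\pi eq/D)^{D/2}e^{-o(D)}\ge e^{1.06D}$. Let $\Delta(y)$ be the distance from $y$ to the cube $[-200r,200r]^D$. The centers of the balls that meet the cube fill a volume of at most
\[
\int_{\R^D}e^{(q-\Delta(y)^2)/50}\,dy=e^{q/50}\bigl(400r+\sqrt{50\pi}\bigr)^D\le e^{0.03D}|\cA_m| .
\]
Integrating over all centers gives $|S|\,e^{1.06D}\le e^{0.97D}e^{0.03D}|\cA_m|$. This contradicts the density of $S$.
\end{proof}

\begin{lemma}[Several Distances]\label{lem:multi}
For every $J\ge1$ there is $c_J>0$, depending only on $J$, such that the following holds for all sufficiently large $D$. Let $q_1,\dots,q_J$ be admissible primes. Every $S\subseteq(\cA_m)^J$ of density at least $e^{-c_JD}$ contains $a,a'$ with $\|a_j-a'_j\|_2^2=2q_j$ for all $j\le J$.
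\end{lemma}

\begin{proof}
We use induction on $J$. The case $J=1$ is Lemma~\ref{lem:FW}. For $J>1$, put $h=\lceil2\ln(402r)/c_{J-1}\rceil$ and $c_J=1/(40h)$. For $a\in\cA_m$, let $S_a\subseteq(\cA_m)^{J-1}$ be the fiber of $S$ over $a$. Call a pair $a,a'$ \emph{thin} if $S_a\cap S_{a'}$ has density less than $e^{-c_{J-1}D}$.

Pick $h$ independent uniform elements of $(\cA_m)^{J-1}$, and let $T$ be the set of those $a$ whose fiber contains all of them. By convexity, $\mathbb E|T|\ge e^{-D/40}|\cA_m|$. The expected number of thin pairs in $T$ is at most $|\cA_m|^2e^{-hc_{J-1}D}\le1$. After deleting one point from each thin pair, some outcome leaves a set of density at least $e^{-D/20}$ with no thin pair. By Lemma~\ref{lem:FW}, it contains $a_1,a_1'$ at squared distance $2q_1$. Now apply the induction hypothesis to $S_{a_1}\cap S_{a_1'}$.
\end{proof}

\section{Construction of the Point-Set}\label{sec:construction}

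We fix a sufficiently large odd integer $M$, and then let $n\to\infty$. Constants hidden in $O(\cdot)$ depend on neither $M$ nor $n$, while those in $O_M(\cdot)$ may depend on $M$. Put
\[
H=M^{50},\qquad m=2M^2,\qquad\tau=3\rho^2m\sum_{i=0}^{900}M^i=O(M^2H^{18}).
\]

\subsection{Certificates}

For $t\in\OK$ and $Q=(Q_0,\dots,Q_{900})\in\OK^{901}$, define
\begin{equation}\label{eq:s}
s(t,Q)=4\rho^2t^{18}+\sum_{i=0}^{900}M^iQ_i-\tau .
\end{equation}
We want to certify that $\Tr s(t,Q)=0$ by equations of low degree with small coefficients. To keep the coefficients small, we compute digit by digit in base $M$.

A \emph{certificate} for $(t,Q)$ is a vector $w\in K^k$, where $k=M^4+O(1)$. Its first entry is $1$, and its last entry is called $w_*$. The entries in between are $M^4$ \emph{free entries} and the coefficients of the following polynomials in a variable $X$:
\begin{itemize}
\item $\pi_1$, of degree at most $100$;
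\item $\pi_2,\dots,\pi_{18}$, $y_1,\dots,y_{16}$ and $y'_1,\dots,y'_{16}$, of degree at most $1800$;
\item $\chi_1,\dots,\chi_{18}$, of degree less than $1900$.
\end{itemize}
The entries must satisfy the equations below, where $\gamma_j$ acts on the coefficients of a polynomial.
\begin{align}
\pi_1(M)&=t,\tag{C1}\\
\pi_j\pi_1-\pi_{j+1}&=(X-M)\chi_j&&(1\le j\le17),\tag{C2}\\
y'_j&=\gamma_jy_j&&(1\le j\le16),\tag{C3}\\
4\rho^2\pi_{18}+\sum_{i=0}^{900}(Q_i-3\rho^2m)X^i-\sum_{j=1}^{16}(y'_j-y_j)&=(X-M)\chi_{18},\tag{C4}\\
w_*&=\sum_{i<k}w_i^2 .\tag{C5}
\end{align}
Comparing coefficients of $X$ turns these into $O(1)$ scalar equations.

\begin{lemma}[Certificates]\label{lem:cert}
\leavevmode
\begin{enumerate}
\item If $(t,Q)$ has a certificate, then $\Tr s(t,Q)=0$.
\item Suppose that $t\in B(3H^2)$, that $Q_i\in B(O(M^2))$ for all $i$, and that $\Tr s(t,Q)=0$. Then $(t,Q)$ has at least $2^{M^4n}$ certificates $w\in\OK^k$ with $\Tr w_*=O(M^4)\,n$.
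\end{enumerate}
\end{lemma}

\begin{proof}
For the first item, set $X=M$. Then (C1) and (C2) give $\pi_{18}(M)=t^{18}$. Next, (C3) and (C4) give $s(t,Q)=\sum_j(\gamma_j-1)y_j(M)$, which has trace zero.

For the second item, use Corollary~\ref{cor:digits} to choose $\pi_j$ with $\pi_j(M)=t^j$ and with coefficients in $B(O(M))$. The degree bounds suffice because $H^2=M^{100}$. We have $\rms(s(t,Q))=O(M^{1800})$. So Lemma~\ref{lem:flow} and Corollary~\ref{cor:digits} give $y_j\in\OK[X]$ with $s(t,Q)=\sum_j(\gamma_j-1)y_j(M)$ and with coefficients of $\rms$ at most $O(M)$. Define $y'_j$ by (C3).

Let $\sum_i f_iX^i$ be the left side of (C2) or (C4). It lies in $\OK[X]$, vanishes at $X=M$, and has $\rms(f_i)=O(M^2)$. Its quotient $\sum_i g_iX^i$ by $X-M$ lies in $\OK[X]$. It satisfies $g_i=(g_{i-1}-f_i)/M$ with $g_{-1}=0$, so $\rms(g_i)=O(M)$. This defines the $\chi_j$.

Finally, choose the free entries arbitrarily in $B(2r)$, and define $w_*$ by (C5). There are at least $2^{M^4n}$ choices, and $\Tr w_*=n\sum_{i<k}\rms(w_i)^2=O(M^4)\,n$.
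\end{proof}

\subsection{The Points}

Our ground set is $\Omega=\{\pm1\}^\Sigma\times\cA\times Z\times U$. The four components of an element $\omega=(b,a,z,u)$ are as follows.

\begin{itemize}
\item \emph{Signs.} For each $b\in\{\pm1\}^\Sigma$, fix $v_b\in\OK$ with $|\sigma v_b-Hb_\sigma|\le r$ for all $\sigma$. It exists by Lemma~\ref{lem:round}.
\item \emph{Tuning coordinates.} $\cA=(\cA_m)^{2703}$. The blocks of $a\in\cA$ are denoted by $a_{ij}$, for $0\le i\le900$ and $1\le j\le3$. Note that $|\cA|=e^{O(M^2n)}$.
\item \emph{Certificate coordinates.} $Z$ is the set of $M^3\times k$ matrices with entries in $B(M^{13})$. We collect $a$ and $z$ in the vector
\[
f(a,z)=(\rho a,\ z,\ \gamma_1z,\dots,\gamma_{16}z)\in B(M^{13})^F,\qquad F=O(M^7).
\]
\item \emph{Polar coordinates.} $U=B(M^{21})^F$.
\end{itemize}
To $\omega$ we assign the vector $x(\omega)=(v_b,f(a,z),u)\in\OK^{2F+1}$. The map $\omega\mapsto x(\omega)$ is injective.

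For two elements $\omega,\omega'$ with vectors $x,x'$, define
\[
t=H^2+\langle x,x'\rangle,\qquad Q_i=\sum_{j=1}^3\bigl\langle\rho a_{ij}-\rho a'_{ij},\ \rho a_{ij}-\rho a'_{ij}\bigr\rangle .
\]
Then $Q_i\in B(O(M^2))$. The coordinates other than $v_b$ contribute at most $O(M^{49})\le H$ to $|\sigma t|$. Hence
\begin{equation}\label{eq:t}
|\sigma t|\le3H^2\ \text{ for all }\sigma,\qquad\text{and}\qquad|\sigma t|\le4rH\ \text{ whenever }b_\sigma\ne b'_\sigma .
\end{equation}

\subsection{The Inner Product}

Let $W$ be a row of $z-z'$, and let $\lambda$ be its first entry. Substitute $w=W/\lambda$ into the scalar equations (C1)--(C5) and clear denominators. That is, multiply (C1) and (C4) by $\lambda$, multiply (C2) and (C5) by $\lambda^2$, and multiply (C3) by $\lambda\cdot\gamma_j\lambda$. We call the difference of the two sides of a resulting equation a \emph{test}. There are $O(M^3)$ tests over all rows.

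The conjugates $\gamma_jz$ are among the coordinates of $x$. So every test $E$ is a polynomial in the coordinates of $x$ and $x'$ with coefficients in $\Z$. It has degree at most $3$ in each of $x$ and $x'$, and the absolute values of its coefficients sum to $O(H^2)$. Exchanging $x$ and $x'$ changes $E$ at most by a sign. If a row $W$ is a multiple of a certificate for $(t,Q)$, possibly the zero multiple, then its tests vanish.

Define
\[
\kappa(x,x')=s(t,Q)+\tau\sum_EE(x,x')^2,\qquad\Psi(\omega,\omega')=\Tr\kappa(x(\omega),x(\omega'))\in\Z .
\]

\begin{lemma}[Linear Dimension]\label{lem:psd}
There are a constant $d_0=d_0(M)$ and an injective map $\phi:\Omega\to\R^{d_0n}$ such that $\Psi(\omega,\omega')$ is the Euclidean inner product of $\phi(\omega)$ and $\phi(\omega')$.
\end{lemma}

\begin{proof}
Write $\kappa(x,x')=\sum_{\mu,\nu}C_{\mu\nu}\,x^\mu x'^{\,\nu}$, where $\mu$ and $\nu$ range over the $d_0$ monomials of degree at most $18$ in $2F+1$ variables. The integer matrix $C$ is symmetric.

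The term $4\rho^2(H^2+\langle x,x'\rangle)^{18}$ contributes a diagonal matrix with positive diagonal entries. These entries are at least $H^{24}$ on the monomials of degree at most $6$. The remaining terms of $\kappa$ involve only monomials of degree at most $6$. The absolute values of their coefficients sum to $O(\tau M^3H^4)=O(M^5H^{22})<H^{24}$. Thus $C$ is strictly diagonally dominant, and so it is positive definite.

Let $\phi(\omega)$ be the concatenation, over $\sigma\in\Sigma$, of the vectors $C^{1/2}\bigl((\sigma x(\omega))^\mu\bigr)_\mu$. The inner product of $\phi(\omega)$ and $\phi(\omega')$ is $\sum_\sigma\kappa(\sigma x,\sigma x')=\Psi(\omega,\omega')$. The map is injective because $C$ is invertible and the monomials include all the variables.
\end{proof}

Call a pair $\omega,\omega'$ \emph{degenerate} if $z-z'$ vanishes outside its last column.

\begin{lemma}[Nonnegativity]\label{lem:sound}
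If $\omega,\omega'$ is not degenerate, then $\Psi(\omega,\omega')\ge0$. If in addition all tests vanish, then $\Psi(\omega,\omega')=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:s}, $\sigma(s(t,Q))\ge-\tau$ for every $\sigma$. If some test $E$ is nonzero, then $\Tr E^2\ge n$ by \eqref{eq:amgm}. In that case $\Psi\ge-\tau n+\tau n=0$.

Suppose now that all tests vanish. In a row $W$ with $\lambda=0$, the test from (C5) reads $\sum_{i<k}W_i^2=0$. Since $K$ is totally real, such a row vanishes outside its last entry. The pair is not degenerate, so some row has $\lambda\ne0$. For that row, $W/\lambda$ is a certificate for $(t,Q)$. By Lemma~\ref{lem:cert}, $\Psi=\Tr s(t,Q)=0$.
\end{proof}

Each $\omega$ belongs to at most
\begin{equation}\label{eq:delta0}
\Delta_0:=2^n\,|\cA|\,|U|\,(2M^{13}+1)^{M^3n}=|U|\,e^{O(M^3(\log M)\,n)}
\end{equation}
degenerate pairs.

\section{Analysis}\label{sec:analysis}

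Let $\mathcal G$ be the graph on $\Omega$ in which distinct $\omega,\omega'$ are adjacent when $\Psi(\omega,\omega')=0$. Put
\[
\varepsilon=H^{-18},\qquad\beta=e^{-\varepsilon^2n/4}.
\]
We first show that every set of density $\beta$ contains many weak polar-pairs. We then find many edges of $\mathcal G$ inside each of them. Finally, we remove the degenerate pairs.

\subsection{Polar-Pairs in Dense Sets}

Write $\Phi=\cA\times Z$. Given $b,b'\in\{\pm1\}^\Sigma$, $y,y'\in\OK^F$ and $\alpha,\alpha'\in\OK$, let
\[
\Phi_{y,y',\alpha,\alpha'}=\{\varphi\in\Phi:\ \langle f(\varphi),y'\rangle=\alpha,\ \ \langle y,f(\varphi)\rangle=\alpha'\},
\]
and for $\varphi$ in this set define
\[
\omega_+(\varphi)=(b,\ \varphi,\ y+f(\varphi)),\qquad\omega_-(\varphi)=(b',\ \varphi,\ y'-f(\varphi)).
\]
For any $\varphi_1,\varphi_2\in\Phi_{y,y',\alpha,\alpha'}$, with $f_i=f(\varphi_i)$, we have
\begin{equation}\label{eq:polar}
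\langle f_1,f_2\rangle+\langle y+f_1,\ y'-f_2\rangle=\langle y,y'\rangle+\alpha-\alpha' .
\end{equation}
So the vectors of the points $\omega_+(\varphi)$ and those of the points $\omega_-(\varphi)$ form a weak polar-pair over $K$. In particular, $t$ takes the same value on all crossing pairs.

\begin{lemma}[Many Polar-Pairs]\label{lem:polar}
Let $Y\subseteq\Omega$ have density at least $\beta$. There are $b,b'$ that agree in at most $\varepsilon n$ coordinates, and at least $\frac12\,64^{-n}|U|^2$ tuples $(y,y',\alpha,\alpha')$, for which the set
\[
S_{y,y',\alpha,\alpha'}=\{\varphi\in\Phi_{y,y',\alpha,\alpha'}:\ \omega_+(\varphi)\in Y,\ \omega_-(\varphi)\in Y\}
\]
has density at least $H^{-3n}$ in $\Phi$.
\end{lemma}

\begin{proof}
For at least a $\beta/2$ fraction of the pairs $(\varphi,u)\in\Phi\times U$, the set $\{b:(b,\varphi,u)\in Y\}$ has density at least $\beta/2$. By Fact~\ref{fact:kle}, each such set contains two points that agree in at most $\varepsilon n$ coordinates. By the pigeonhole principle, there is one such pair $b,b'$ for which
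\[
T=\{(\varphi,u):\ (b,\varphi,u)\in Y,\ (b',\varphi,u)\in Y\}
\]
has density at least $4^{-n}\beta/2\ge8^{-n}$. By the Cauchy--Schwarz inequality, there are at least $64^{-n}|\Phi||U|^2$ triples $(\varphi,u,u')$ with $(\varphi,u)\in T$ and $(\varphi,u')\in T$.

Assign to such a triple the tuple
\[
y=u-f(\varphi),\qquad y'=u'+f(\varphi),\qquad\alpha=\langle f(\varphi),y'\rangle,\qquad\alpha'=\langle y,f(\varphi)\rangle .
\]
Then $\varphi\in S_{y,y',\alpha,\alpha'}$, and the triple is determined by $\varphi$ and the tuple.

The vectors $y,y'$ lie in $B(M^{21}+M^{13})^F$. By \eqref{eq:count}, this set has size at most $(1+O(M^{-8}))^{Fn}|U|\le2^n|U|$. Also $\alpha,\alpha'\in B(H)$. So at most $(36H^2)^n|U|^2$ tuples occur. The tuples whose set has density below $H^{-3n}$ account for at most $(36/H)^n|\Phi||U|^2$ triples, which is less than half of all triples. Every other tuple accounts for at most $|\Phi|$ triples, and the lemma follows.
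\end{proof}

\subsection{Orthogonal Pairs in Dense Sets}

\begin{lemma}[Many Orthogonal Pairs]\label{lem:many}
Every $Y\subseteq\Omega$ of density at least $\beta$ contains a vertex with at least $e^n\Delta_0$ neighbors in $Y$.
\end{lemma}

\begin{proof}
Take $b,b'$ and one of the tuples from Lemma~\ref{lem:polar}, and let $S\subseteq\cA\times Z$ be its set. By \eqref{eq:polar}, all pairs $\omega_+(\varphi_1),\omega_-(\varphi_2)$ with $\varphi_1,\varphi_2\in S$ have the same value $t$. We choose the tuning coordinates of such a pair first, and its certificate coordinates second.

\medskip\noindent\emph{Step 1: making the trace zero.}
Let $N=\Tr t^{18}$, a nonnegative integer. By \eqref{eq:t},
\[
N\le n(4rH)^{18}+\varepsilon n(3H^2)^{18}=O(M^{900})\,n .
\]
So $N=\sum_{i=0}^{900}M^iN_i$ with integers $0\le N_i\le Mn$. Recall that $D=mn=2M^2n$. Each number $3D/2-2N_i$ is odd, because $M$ and $n$ are odd, and it lies within $D/M$ of $3D/2$. By Fact~\ref{fact:primes}, it equals $q_{i1}+q_{i2}+q_{i3}$ for some admissible primes $q_{ij}$.

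For at least an $H^{-3n}/2$ fraction of all $z\in Z$, the fiber $\{a:(a,z)\in S\}$ has density at least $H^{-3n}/2$. This exceeds $e^{-c_{2703}D}$, since $D=2M^2n$ and $M$ is large. By Lemma~\ref{lem:multi}, each such fiber contains $a,a'$ with $\|a_{ij}-a'_{ij}\|_2^2=2q_{ij}$ for all $i,j$. By the pigeonhole principle, there is one such pair $a,a'$ for which
\[
Z'=\{z\in Z:\ (a,z)\in S,\ (a',z)\in S\}
\]
has size at least $\frac12H^{-3n}|\cA|^{-2}|Z|=e^{-O(M^2n)}|Z|$.

The pair $a,a'$ determines $Q$. We have $\Tr Q_i=2\rho^2\sum_jq_{ij}=\rho^2(3mn-4N_i)$. Therefore
\[
\Tr s(t,Q)=4\rho^2N+\rho^2\sum_{i=0}^{900}M^i(3mn-4N_i)-\tau n=0 .
\]

\medskip\noindent\emph{Step 2: writing a certificate.}
Let $w$ be one of the $2^{M^4n}$ certificates for $(t,Q)$ given by Lemma~\ref{lem:cert}. Since $w_1=1$, (C5) gives $\sigma w_*\ge\max_i|\sigma w_i|\ge1$ for every $\sigma$. By the AM--GM inequality, $\prod_\sigma\sigma w_*\le(O(M^4))^n$.

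Consider the box $\{\xi\in\R^n:|\xi_\sigma|\le M^5/\sigma w_*\text{ for all }\sigma\}$. It has volume at least $(\Omega(M))^n$. A symmetric convex body of volume $v$ contains at least $v/(2^n\covol(\OK))$ points of $\OK$. Indeed, some translate of half the body contains that many, and we may subtract one of them from all. So the box contains at least $2^n$ elements $\lambda\in\OK$. For each of them, $\lambda w\in B(M^5)^k$.

Let $L_w$ be the additive group of $M^3\times k$ matrices all of whose rows lie in $\OK w$. Let $Z^+$ be the set of $M^3\times k$ matrices with entries in $B(M^{13}+M^5)$. By \eqref{eq:count},
\[
|Z^+|\le(1+O(M^{-8}))^{M^3kn}|Z|\le2^n|Z| .
\]
Every coset of $L_w$ that meets $Z$ has at least $2^{M^3n}$ elements in $Z^+$. Hence at most $2^{n-M^3n}|Z|\le|Z'|/2$ cosets meet $Z$. Consequently, for at least $|Z'|/2$ elements $z\in Z'$ there is $z'\in Z'$ with $z-z'\in L_w\setminus\{0\}$.

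For such $z$ and $z'$, consider the points $\omega_+(a,z)$ and $\omega_-(a',z')$ of $Y$. By \eqref{eq:polar}, their values of $t$ and $Q$ are those for which $w$ is a certificate. Every row of $z-z'$ is a multiple of $w$, so all tests vanish. Some row is a nonzero multiple and $w_1=1$, so the pair is not degenerate. By Lemma~\ref{lem:sound}, it is an edge of $\mathcal G$.

\medskip\noindent\emph{Step 3: counting.}
The ordered pair $(\omega_+(a,z),\omega_-(a',z'))$ determines $z$ and the tuple $(y,y',\alpha,\alpha')$. It also determines $w$, which is any nonzero row of $z-z'$ divided by its first entry. So the number of ordered adjacent pairs in $Y$ is at least
\[
\tfrac12\,64^{-n}|U|^2\cdot2^{M^4n}\cdot e^{-O(M^2n)}|Z| .
\]
On the other hand, \eqref{eq:delta0} gives $|\Omega|\Delta_0=|U|^2|Z|\,e^{O(M^3(\log M)\,n)}$. For large $M$, the first quantity exceeds $e^n|\Omega|\Delta_0$. Averaging over the vertices of $Y$ proves the lemma.
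\end{proof}

\subsection{Removing the Degenerate Pairs}

\begin{lemma}[Sparsification]\label{lem:sparse}
There is a nonempty set $\Omega'\subseteq\Omega$ in which no two distinct elements form a degenerate pair, and such that every independent set of $\mathcal G$ contained in $\Omega'$ has size at most $36\beta|\Omega'|$.
\end{lemma}

\begin{proof}
Put $\Delta=e^n\Delta_0$. Lemma~\ref{lem:many} implies that $\Delta\le|\Omega|$. Fix an ordering of $\Omega$.

Given an independent set $I$, start with $Y=\Omega$ and $T=\emptyset$, and repeat the following step while $|Y|\ge\beta|\Omega|$. Take the first vertex $\omega$ of maximum degree in $\mathcal G[Y]$, and delete it from $Y$. If $\omega\in I$, add it to $T$ and delete its neighbors from $Y$ as well.

By Lemma~\ref{lem:many}, each addition to $T$ deletes at least $\Delta$ vertices. So at the end $|T|\le|\Omega|/\Delta$ and $I\subseteq T\cup Y$. The final set $Y$ is determined by $T$, because the process can be replayed from $T$ alone. Thus there is a family of at most $(|\Omega|+1)^{|\Omega|/\Delta}$ sets, each of size at most $2\beta|\Omega|$, such that every independent set lies in one of them.

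Now keep each element of $\Omega$ independently with probability $1/(4\Delta_0)$. The expected sample size is $\mu=|\Omega|/(4\Delta_0)\ge e^n/4$. By Chernoff's bound, a fixed member of the family contains more than $12\beta\mu$ sampled elements with probability at most $2^{-12\beta\mu}$. Since $\log|\Omega|=O_M(n)$, the family has at most $\exp(O_M(n)\,e^{-n}\mu)$ members, and $ne^{-n}=o(\beta)$. Hence, with probability $1-o(1)$, every independent set in the sample has size at most $12\beta\mu$, and the sample has at least $0.9\mu$ elements.

Delete every sampled element that forms a degenerate pair with another sampled element. The expected number of deletions is at most $\mu/4$. So with probability at least $1/2$ there are at most $\mu/2$ deletions. Some outcome therefore leaves a set $\Omega'$ with $|\Omega'|\ge\mu/3$, and this set has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
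Given a large $d$, let $n$ be the largest power of $p$ with $d_0n\le d$. Then $n\ge d/(pd_0)$. Let $\Omega'$ be the set from Lemma~\ref{lem:sparse}.

For a pair $\omega=\omega'$, all tests and all $Q_i$ vanish, and $H^2\le\sigma t\le3H^2$ for every $\sigma$. So $\Psi(\omega,\omega)$ is a positive integer of size $O_M(n)$. Let $\Omega''\subseteq\Omega'$ be a largest subset on which $\Psi(\omega,\omega)$ takes a single value $\psi$. Then $|\Omega''|\ge|\Omega'|/O_M(n)$. Define
\[
P=\{\phi(\omega)/\sqrt\psi:\ \omega\in\Omega''\}\subseteq\R^{d_0n}\subseteq\R^d .
\]
By Lemma~\ref{lem:psd}, $P$ consists of $|\Omega''|$ unit vectors. By Lemma~\ref{lem:sound}, their inner products are nonnegative. A subset of $P$ without an orthogonal pair corresponds to an independent set of $\mathcal G$. Its size is therefore at most
\[
36\beta|\Omega'|\le O_M(n)\,e^{-\varepsilon^2n/4}\,|P|\le c^{-d}|P|,\qquad\text{where }c=\exp\Bigl(\frac{\varepsilon^2}{5pd_0}\Bigr).
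\]
Since $M$ is an absolute constant, so is $c$.
\end{proof}

\section{Conclusion and Discussion}

We have shown that the Borsuk number grows exponentially with the dimension. The base of the exponent remains unknown, and our argument gives no useful estimate of it. A construction with a reasonable constant would probably have to avoid both the large root discriminant of our fields and the high degree of our kernel.

Scaled to diameter one, our point-sets lie on a sphere of radius $1/\sqrt2$. Kalai \cite{Kal15} also asked about smaller spheres. We expect the same growth on every sphere of radius above $1/2$.

\begin{conjecture}[Borsuk's Problem on Small Spheres]
For every $R>1/2$ there is $c_R>1$ such that, for all large $d$, some set of diameter one on a sphere of radius $R$ in $\R^d$ cannot be split into fewer than $c_R^{\,d}$ parts of smaller diameter.
\end{conjecture}

Finally, the original counterexample of Kahn and Kalai consists of $0/1$ vectors, while our construction depends on the real embeddings of a number field. We do not know whether an exponential bound holds for subsets of $\{0,1\}^d$.

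\end{document}
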